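\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{cor}[defi]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[defi]{Remark}
\numberwithin{equation}{section}

\newcommand{\1}{\mathbf{1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\II}{I\!I}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Unitary forms and corank]{Unitary forms for holomorphic vertex operator algebras of corank less than $24$}
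\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 17B69; Secondary 11F55}

\begin{abstract}
We prove that a strongly regular holomorphic vertex operator algebra $V$ of any central charge $c$ is unitary whenever $c-\rank V_1<24$. For $c=24$ this is the known case $V_1\neq0$. The method is to join $V$ to a lattice VOA by orbifold constructions of prime order, using Borcherds products of singular weight. A variant with Ising vectors also applies when $V_1=0$. The case $c-\rank V_1=24$ is shown to be equivalent to the case of moonshine type, which remains open.
\end{abstract}
\maketitle

\section{Introduction}

Strongly regular holomorphic vertex operator algebras (VOAs) of central charge at most $24$ have been classified, apart from those of \emph{moonshine type}, that is, of central charge $24$ with $V_1=0$ (see \cite{HM} and its references). No such list is expected in larger central charge. Nevertheless, every strongly regular holomorphic VOA is conjectured to be unitary \cite[Conjecture 14.1]{CC}. Lam \cite{La} and, independently, Carpi, Gaudio, Giorgetti and Hillier \cite{CGGH} proved this for central charge $24$ and $V_1\neq0$. In this article we remove the restriction on the central charge. Define the \emph{corank} of a VOA $V$ of central charge $c$ by
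\[
d(V)=c-\rank V_1 .
\]
We prove that \emph{every strongly regular holomorphic VOA with $d(V)<24$ is unitary} (Theorem \ref{main}). For $c=24$ the hypothesis says exactly that $V_1\ne0$. For $c=32$ it says that $\rank V_1\geq9$. A pair of orthogonal Ising vectors can take the place of one unit of rank (Theorem \ref{mainIsing}), so the method also reaches VOAs with $V_1=0$.

The two earlier proofs depend on special features of central charge $24$. Lam uses an explicit orbifold construction of each $V$ from a Niemeier lattice VOA, together with information on $\Aut(V)$. The proof in \cite{CGGH} uses the fact that a semisimple $V_1$ generates a conformal affine subVOA. Neither is available for $c>24$.

We start instead from the dual pair $V_L\otimes W\subset V$ attached to a Cartan subalgebra of $V_1$, as in \cite{Ma,Ho,MR}. If $L$ has a proper even overlattice, an orbifold construction of prime order enlarges $L$ or raises the rank. If $L$ is maximal and $d(V)\le24$, the characters of the $W$-modules in $V$ lift to a holomorphic Borcherds product. Since $W_1=0$, this product has singular weight, and a theorem of Wang and Williams \cite{WW} excludes $0<d(V)<24$. Thus a holomorphic VOA of corank less than $24$ is joined to a lattice VOA by a chain of orbifold constructions (Theorem \ref{chain}). We then carry the unitary form along the chain. The classification in central charge $24$ is not used.

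We do not prove the full conjecture, and we do not settle the case of moonshine type. We do show that this case is the only obstacle to replacing $d(V)<24$ by $d(V)\leq24$ (Theorem \ref{boundary}).

The article is arranged as follows. Section 2 recalls unitary VOAs and simple current extensions. Section 3 treats the lattice subVOA $V_L$ and the case where $L$ is maximal. Section 4 constructs the chain of orbifolds. In Section 5 we extend unitary forms to simple current extensions and deduce the main theorems.

\medskip
\paragraph{\bf Related work.}
A recent preprint \cite{OAI} proves that every simple unitary strongly regular VOA is completely unitary. Together with the extension theorem of \cite{CGGH}, this implies our Theorem \ref{ascent}. We claim no priority for that theorem, and give a direct proof so as not to depend on \cite{OAI}. These results assume a unitary conformal subVOA, and our task is to produce one. M\"oller and Rayhaun \cite{MR} propose orbifold equivalence as an analogue of Kneser's neighbours for lattices, and Theorem \ref{chain} supports their conjectural picture. The relation between central charge $24$ and products of singular weight is well known; see for instance \cite{SWW}.

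\section{Unitary VOA and simple currents}

A VOA is \emph{strongly regular} if it is rational, $C_2$-cofinite, self-dual and of CFT-type. From now on, holomorphic VOAs are understood to be strongly regular. A subVOA is \emph{conformal} if it has the same conformal vector as the ambient VOA.

Let $U$ be strongly regular. Then $U$ is simple, and $\Rep(U)$ is a modular tensor category \cite{Hu2}. The subVOA fixed by a finite solvable group of automorphisms is again strongly regular \cite{Mi2,CM}. There is a unique invariant bilinear form $\la\,,\ra$ on $U$ with $\la\1,\1\ra=1$, and it is symmetric and non-degenerate \cite{Li}. For a quasi-primary vector $x$ of weight $m$, invariance reads
\begin{equation}\label{inv}
\la Y(x,z)u,v\ra=(-1)^mz^{-2m}\la u,Y(x,z^{-1})v\ra .
\end{equation}
By uniqueness, automorphisms preserve the form, and every anti-linear automorphism $\phi$ satisfies $\la\phi u,\phi v\ra=\overline{\la u,v\ra}$.

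\begin{defi}[\cite{DL,CKLW}]
A \emph{unitary structure} on $U$ is an anti-linear involutive automorphism $\phi$ for which the Hermitian form $(u,v)=\la u,\phi v\ra$ is positive definite. We call $U$ \emph{unitary} if it has one.
\end{defi}

Lattice VOAs, the Moonshine VOA $V^\natural$, and tensor products of unitary VOAs are unitary \cite{DL}.

We say that $U$ has \emph{group-like fusion} if all irreducible $U$-modules are simple currents. Their classes then form a finite abelian group $D(U)$. We call $U$ \emph{positive} if every irreducible module $N\not\cong U$ has conformal weight $\rho(N)>0$. A \emph{simple current extension} of $U$ is a simple VOA $V=\bigoplus_{b\in B}V^b$, graded by a finite abelian group, with $V^0=U$ and the $V^b$ pairwise inequivalent simple currents. It is determined by the $U$-modules $V^b$, up to an isomorphism which is the identity on $U$ \cite[Proposition 5.3]{DM}.

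\begin{thm}[{\cite[Sections 3 and 4]{EMS}}]\label{EMS}
Let $U$ be strongly regular and positive, with group-like fusion. Then $\rho \bmod 1$ is a non-degenerate quadratic form on $D(U)$. For each isotropic subgroup $H$, the sum $\bigoplus_{N\in H}N$ is a strongly regular simple current extension of $U$. It is holomorphic if $H=H^\perp$.
\end{thm}

\subsection{Unitary structures and compact groups}
The next lemma is known; compare the appendix of \cite{CGGH}.

\begin{lem}\label{descent}
Let $U$ be strongly regular and unitary, and let $G<\Aut(U)$ be compact. Then some unitary structure commutes with $G$. In particular, $U^G$ is unitary.
\end{lem}

\begin{proof}
Fix a unitary structure $\phi$. As $U$ is finitely generated, $\Aut(U)$ is an algebraic subgroup of $GL(\bigoplus_{j\le m}U_j)$ for large $m$ \cite{DG}. It is closed under taking adjoints, since $g^*=\phi g^{-1}\phi$. By \cite{Mos}, its unitary elements form a maximal compact subgroup. These are the elements commuting with $\phi$. Hence $k^{-1}Gk$ commutes with $\phi$ for some $k\in\Aut(U)$, and $k\phi k^{-1}$ is the required structure.
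\end{proof}

\section{Lattice subVOA}

We write $\la\,|\,\ra$ for the form of a lattice $L$, and $L^*$ for its dual. Put $e(x)=\exp(2\pi ix)$ and $q=e(\tau)$. An even lattice is \emph{maximal} if it has no proper even overlattice. Equivalently, $L^*/L$ has no non-zero isotropic element.

\begin{thm}[\cite{DM,Ma,CKLR}; see also {\cite[Section 2.3]{MR}}]\label{pair}
Let $V$ be strongly regular. Then $V_1$ is reductive. Let $\h$ be a Cartan subalgebra of $V_1$ and let $W$ be its commutant in $V$.
\begin{enumerate}[{\rm(1)}]
\item The commutant of $W$ is a lattice VOA $V_L$, where $L$ is positive definite and even and $\h=\C\otimes L$.
\item $W$ is strongly regular of central charge $d(V)$, with $W_1=0$, and $V_L\otimes W$ is a conformal subVOA of $V$.
\item If $V$ is holomorphic, then $d(V)\ge0$, with equality only if $V$ is a lattice VOA.
\end{enumerate}
\end{thm}

We call $L$ the \emph{associated lattice} of $V$. Note that if $V$ has a conformal subVOA $V_K\otimes C$, then $\C\otimes K$ acts semisimply on $V$ and so lies in a Cartan subalgebra of $V_1$. In particular $\rank V_1\geq\rank K$.

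\begin{lem}\label{factor}
Let $X$ be strongly regular and let $K$ be a positive definite even lattice. If $X\otimes V_K$ is unitary, then so is $X$.
\end{lem}

\begin{proof}
By Lemma \ref{descent}, some unitary structure $\phi$ commutes with the compact torus $\{\exp(2\pi iu(0))\mid u\in\R\otimes K\}$. For $u\in\R\otimes K$, the weight one vector $w=u+\phi u$ then satisfies $w(0)=0$. So $w$ is central in the weight one Lie algebra and lies in a Cartan subalgebra. Theorem \ref{pair}(1) forces $w=0$. Hence $\phi$ preserves $\C\otimes K$ and its commutant $X$.
\end{proof}

\subsection{A vector-valued modular form}
Let $V$ be holomorphic of central charge $c$, and keep the notation of Theorem \ref{pair}. Put $n=\rank L$, $d=c-n$, $r=24-d$ and $D=L^*/L$. Decompose
\[
V=\bigoplus_{\lambda\in D}V_{\lambda+L}\otimes W^\lambda ,\qquad W^0=W,
\]
where the $W^\lambda$ are $W$-modules. Set
\[
\chi_\lambda(\tau)=\tr_{W^\lambda}q^{L_W(0)-d/24},\qquad F_\lambda=\chi_\lambda/\eta^{r},
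\]
where $\eta$ is the Dedekind eta function.

\begin{lem}\label{F}
The functions $F_\lambda$ are holomorphic on the upper half plane and meromorphic at $\infty$, and
\begin{align*}
F_\lambda(\tau+1)&=e(-\la\lambda|\lambda\ra/2)F_\lambda(\tau),\\
F_\lambda(-1/\tau)&=(\tau/i)^{-r/2}|D|^{-1/2}\sum_{\mu\in D}e(\la\lambda|\mu\ra)F_\mu(\tau).
\end{align*}
Moreover $F_0=q^{-1}+r+O(q)$. If $r\geq0$, all Fourier coefficients of the $F_\lambda$ are non-negative integers.
\end{lem}

\begin{proof}
We have $F_\lambda=q^{-1}\prod_{j\geq1}(1-q^j)^{-r}\tr_{W^\lambda}q^{L_W(0)}$. The weights of $W^\lambda$ lie in $-\la\lambda|\lambda\ra/2+\Z$, and $W_1=0$. This gives everything except the formula for $F_\lambda(-1/\tau)$.

For $u\in\h$ put $\Theta_\lambda(\tau,u)=\sum_{\alpha\in\lambda+L}e(\la\alpha|u\ra)q^{\la\alpha|\alpha\ra/2}$. Then
\[
Z(\tau,u):=\tr_V e(u(0))\,q^{L(0)-c/24}=\eta(\tau)^{-n}\sum_\lambda\chi_\lambda(\tau)\Theta_\lambda(\tau,u).
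\]
By \cite{KM}, $Z(-1/\tau,u/\tau)$ is a constant multiple of $e(\la u|u\ra/2\tau)Z(\tau,u)$. Evaluation at $(i,0)$ shows that the constant is $1$. Poisson summation gives
\[
\Theta_\lambda(-1/\tau,u/\tau)=(\tau/i)^{n/2}e(\la u|u\ra/2\tau)|D|^{-1/2}\sum_\mu e(-\la\lambda|\mu\ra)\Theta_\mu(\tau,u).
\]
The $\Theta_\mu(\tau,\cdot)$ are linearly independent. Comparing their coefficients, we find $\chi_\lambda(-1/\tau)=|D|^{-1/2}\sum_\mu e(\la\lambda|\mu\ra)\chi_\mu(\tau)$. Now divide by $\eta(-1/\tau)^r=(\tau/i)^{r/2}\eta(\tau)^r$.
\end{proof}

\subsection{Maximal lattices}
We need two results on automorphic products.

\begin{thm}[{\cite[Theorem 13.3]{Bo}}]\label{Borcherds}
Let $M$ be an even lattice of signature $(2,l)$. Let $F$ be a weakly holomorphic modular form of weight $1-l/2$ for the Weil representation of $M$, whose Fourier coefficients $c_\gamma(m)$, $\gamma\in M^*/M$, are integers for $m\leq0$. Then there is a meromorphic modular form $\Psi$ of weight $c_0(0)/2$, with unitary multiplier, for the discriminant kernel of $M$. Its zeros and poles lie on the divisors $\lambda^\perp$ with $\lambda\in M$ and $\la\lambda|\lambda\ra<0$, and its order along $\lambda^\perp$ is
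\[
\sum_{x>0,\ x\lambda\in M^*}c_{x\lambda}(x^2\la\lambda|\lambda\ra/2).
\]
\end{thm}

The form $\Psi$ is called a Borcherds product, and $l/2-1$ is called the singular weight.

\begin{thm}[{\cite[Theorem 3.1]{WW}}]\label{WW}
If a maximal even lattice of signature $(2,l)$ with $l\geq3$ has a holomorphic Borcherds product of singular weight, then it is isometric to $\II_{2,26}$.
\end{thm}

\begin{prop}\label{maximal}
Let $V$ be holomorphic with $0<d(V)\leq24$, and suppose that its associated lattice $L$ is maximal. Then $d(V)=24$ and $V=V_L\otimes W$, with $L$ unimodular and $W$ of moonshine type.
\end{prop}

\begin{proof}
Here $0\le r<24$. Since $8$ divides $c$, we may form
\[
P=L(-1)\oplus E_8(-1)^{3}\oplus E_8^{c/8}\oplus \II_{1,1}^{2}.
\]
This lattice is maximal and has signature $(c+2,c+r+2)$. By Meyer's theorem, an indefinite rational quadratic space of dimension at least $5$ is isotropic. Splitting off $c$ hyperbolic planes, we obtain $\Q\otimes P\cong Q\oplus(\Q\otimes\II_{1,1})^c$, where $Q$ has signature $(2,r+2)$.

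Meyer's theorem also shows that $Q$ contains a vector $\alpha$ with $\la\alpha|\alpha\ra=-2$. Choose a maximal even lattice $M$ of full rank in $Q$ containing $\alpha$. Maximal even lattices in the same rational space are locally isometric \cite[91:2]{OM}. Applying this to $P$ and $M\oplus\II_{1,1}^c$, we see that $M$ and $L(-1)$ have isometric discriminant forms.

Lemma \ref{F} now says that $F=(F_\lambda)$ is weakly holomorphic of weight $-r/2$ for the Weil representation of $M$. Its Borcherds product $\Psi$ is holomorphic, because the coefficients of $F$ are non-negative. It has weight $r/2$, which is the singular weight. If $r\geq1$, Theorem \ref{WW} gives $r=24$, a contradiction. Hence $r=0$.

Thus $Q$ has signature $(2,2)$ and $\Psi$ has weight $0$. Suppose that $Q$ has no totally isotropic plane. Then the Baily--Borel compactification of the modular surface is a normal compact surface, obtained by adding at most finitely many points. The function $|\Psi|$ is plurisubharmonic on the modular surface. It extends across these points and is therefore constant. But $\Psi$ is not identically zero, and it vanishes on $\alpha^\perp$ because $c_0(-1)=1$. This is a contradiction.

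So $Q\cong\Q\otimes\II_{1,1}^2$. By maximality $M$ is unimodular, and hence so is $L$. Then $V=V_L\otimes W$, and $W$ is holomorphic of central charge $24$ with $W_1=0$.
\end{proof}

\section{Holomorphic VOAs of corank at most $24$}

\subsection{Positivity of cyclic orbifolds}
The orbifold construction of \cite{EMS} requires the twisted modules to have positive conformal weights. M\"oller \cite{Mo} showed that these weights are non-negative. We need the strict inequality.

\begin{prop}\label{positive}
Let $V$ be holomorphic and let $g\in\Aut(V)$ have finite order $n$. Then $U=V^g$ is positive and has group-like fusion, with $|D(U)|=n^2$.
\end{prop}

\begin{proof}
By \cite[Theorem 5.2, Propositions 5.4 and 5.5]{EMS}, which do not assume positivity, $U$ has $n^2$ irreducible modules $N$, and its $S$-matrix satisfies $S_{U,N}=1/n$ for all of them. So each $N$ has categorical dimension $S_{U,N}/S_{U,U}=1$ \cite{Hu2}. Dimension is additive and multiplicative, so $U$ has group-like fusion.

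Write $\chi_N$ for the character of $N$. As $t\to0^+$,
\[
\tfrac1n e^{2\pi(c/24-\rho(N))/t}\le\tfrac1n\chi_N(i/t)\leq\chi_U(it)\leq\chi_V(it)=\chi_V(i/t)=O(e^{2\pi c/24t}).
\]
Hence $\rho(N)\geq0$ for all $N$.

Suppose that $\rho(N)=0$, and let $s$ be the order of $N$ in $D(U)$. Since $N$ has twist $1$ and dimension $1$, its self-braiding is trivial. Therefore $E=\bigoplus_{k=0}^{s-1}N^{\boxtimes k}$ is a commutative algebra with trivial twist, whose multiplication is non-zero on each pair of summands. By \cite{HKL} it is a VOA, and it has no negative weights. In particular $a_jb=0$ for $a,b\in E_0$ and $j\geq0$. So $E_0$ generates a commutative vertex algebra, that is, a commutative associative algebra with product $ab=a_{-1}b$ and derivation $L(-1)$.

The product $N\times N^{-1}\to U$ is a non-zero intertwining operator, and $N^{-1}$ is the contragredient of $N$. By \cite[Sections 5.4 and 5.5]{FHL}, its vacuum component on lowest weight vectors is a non-zero multiple of the natural pairing. As $U_0=\C\1$, there are $v\in N$ and $v'\in N^{-1}$ of weight $0$ with $vv'=\1$. Now $v^s\in U_0$, so
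\[
0=L(-1)v^s=s\,v^{s-1}L(-1)v .
\]
Since $v$ is invertible, $L(-1)v=0$. Thus $v$ is vacuum-like, and $N\cong U$ by \cite{Li}.
\end{proof}

\subsection{Chains of orbifold constructions}

\begin{defi}
Two holomorphic VOAs $V$ and $V'$ are \emph{neighbours} if $V^g\cong (V')^{g'}$ for some automorphisms $g,g'$ of the same prime order $p$. They are \emph{connected} if they are isomorphic or are joined by a finite chain of neighbours.
\end{defi}

In this situation $V$ and $V'$ are simple current extensions of $V^g$ by isotropic subgroups of order $p$. If they are not isomorphic, each is a $\Z_p$-orbifold construction of the other.

\begin{lem}\label{enlarge}
Let $V$ be holomorphic with a conformal subVOA $X\otimes C$, where $X$ and $C$ are strongly regular. Let $X'=\bigoplus_{k\in\Z_p}J^{\boxtimes k}$ be a simple current extension of $X$, with $p$ prime. Then $X'\otimes C$ is a conformal subVOA of $V$ or of a neighbour of $V$.
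\end{lem}

\begin{proof}
Put $U=X\otimes C$ and $I=J\otimes C$. Then $B=X'\otimes C=\bigoplus_k I^{\boxtimes k}$ is a commutative algebra in $\Rep(U)$ with trivial twist. The monodromy of $I$ with an irreducible $U$-module $N$ is a $p$-th root of unity $\zeta(N)$, and $\zeta$ is multiplicative under fusion. So multiplication by $\zeta(N)$ on the $N$-isotypic component of $V$ defines an automorphism $g$ with $g^p=1$.

The strongly regular VOA $A=V^g$ has trivial monodromy with $I$. On $U$-modules having trivial monodromy with $A$, induction $N\mapsto A\boxtimes_UN$ is a braided tensor functor to $\Rep(A)$ which preserves twists \cite{CKM}. Hence $\hat I=A\boxtimes_UI$ is a simple current of $A$ with $\hat I^{\boxtimes p}\cong A$. Also
\[
V'=A\boxtimes_UB=\bigoplus_{k\in\Z_p}\hat I^{\boxtimes k}
\]
is a commutative algebra with trivial twist. By \cite{HKL} it is a VOA, and it contains $A$ and $B$.

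Suppose that $\hat I\cong A$. Then $\Hom_U(I^{\boxtimes k},A)=\Hom_A(\hat I^{\boxtimes k},A)$ is one-dimensional for all $k$. The copies of the $I^{\boxtimes k}$ in $A$ span a subVOA. Products of non-zero vectors are non-zero because $A$ is simple, so this subVOA is a simple current extension of $U$. By uniqueness it is isomorphic to $B$.

Suppose that $\hat I\not\cong A$. Then $A$ is not holomorphic, so $g$ has order $p$. By Proposition \ref{positive}, $A$ is positive and $|D(A)|=p^2$. The subgroup $H$ generated by $\hat I$ is isotropic of order $p$, so $H=H^\perp$. The multiplication of $V'$ is induced from that of $B$, so $V'$ is the simple current extension of $A$ by $H$. It is holomorphic by Theorem \ref{EMS}, and its $\Z_p$-grading shows that it is a neighbour of $V$.
\end{proof}

\begin{thm}\label{chain}
Let $V$ be holomorphic.
\begin{enumerate}[{\rm(1)}]
\item If $d(V)<24$, then $V$ is connected to a lattice VOA.
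\item If $d(V)=24$, then $V$ is connected to a lattice VOA or to $V_N\otimes W$, where $N$ is even unimodular and $W$ is of moonshine type.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\h$, $L$ and $W$ be as in Theorem \ref{pair}. If $L$ is not maximal, it has an even overlattice $L'$ of prime index. Lemma \ref{enlarge} gives a holomorphic VOA $V'$, connected to $V$, with conformal subVOA $V_{L'}\otimes W$. Hence $d(V')\leq d(V)$. If equality holds, then $\h$ is a Cartan subalgebra of $V'_1$, and the associated lattice of $V'$ contains $L'$.

So the pair $(d(V),|L^*/L|)$ of non-negative integers decreases in the lexicographic order. After finitely many steps we reach a holomorphic VOA whose associated lattice is maximal and whose corank is at most $d(V)$. Now apply Theorem \ref{pair}(3) and Proposition \ref{maximal}.
\end{proof}

The same lemma produces weight one vectors from orbifolds of lattice VOAs.

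\begin{prop}\label{solvable}
Let $V$ be holomorphic and let $K$ be a positive definite even lattice, possibly zero.
\begin{enumerate}[{\rm(1)}]
\item Suppose that $V$ has a conformal subVOA $V_K^G\otimes C$, where $G<\Aut(V_K)$ is finite solvable and $C$ is strongly regular. Then $V$ is connected to some $V'$ with $\rank V'_1\geq\rank K$.
\item Suppose that $V$ has a subVOA $X\cong V_K\otimes L(\frac12,0)^{\otimes 2k}$ whose conformal vector lies in $V_2$ and is killed by $L(1)$. Then $V$ is connected to some $V'$ with $\rank V'_1\geq\rank K+k$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Choose a subnormal series $G=G_0\triangleright\dots\triangleright G_m=1$ with factors of prime order. Each $V_K^{G_j}$ is strongly regular, and $V_K^{G_{j+1}}$ is a simple current extension of it \cite{Mc}. After $m$ applications of Lemma \ref{enlarge} we reach a VOA $V'$ with conformal subVOA $V_K\otimes C$.

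(2) Let $C$ be the commutant of $X$. The conformal subVOA $X\otimes C$ is the $X$-isotypic component of $V$. It is obtained from $V$ by taking fixed points three times. First use the finite group $\{\exp(2\pi iu(0))\mid u\in K^*\}$, then the Miyamoto $\tau$-involutions of the $2k$ Ising vectors, and then their $\sigma$-involutions \cite{Mi1}. All three groups are abelian. So $X\otimes C$ is strongly regular, and hence so is its tensor factor $C$.

Finally $L(\frac12,0)^{\otimes2}\cong V_{\Z\alpha}^+$ with $\la\alpha|\alpha\ra=4$ \cite{DMZ}. Thus $X$ is the fixed point subVOA of $V_{K\oplus(\Z\alpha)^k}$ under a group $\Z_2^k$, and (1) applies.
\end{proof}

\section{Unitary form}

\subsection{Simple current extensions}
The next theorem plays the role of the extension criterion in \cite[Section 5]{La}. It needs neither a second automorphism nor any hypothesis on the unitarity of modules. The proof reads off positivity from the leading singularity of a four-point function, a familiar device in conformal field theory.

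\begin{thm}\label{ascent}
Let $U$ be strongly regular and positive, with group-like fusion, and let $V=\bigoplus_{b\in B}V^b$ be a simple current extension of $U$. If $U$ is unitary, then $V$ is unitary.
\end{thm}

Fix a unitary structure $\phi$ on $U$, with norm $\|\cdot\|$. The VOA $V$ is strongly regular by Theorem \ref{EMS}, and its bilinear form pairs $V^b$ with $V^{-b}$. Let $x\in V^b$ and $x'\in V^{-b}$ be lowest weight vectors. They are quasi-primary of the same weight $m$. Let $y,y'\in V$ be homogeneous of the same weight $\ell$, and put
\[
w_k=x_{m+\ell-k-1}\,y,\qquad w'_k=x'_{m+\ell-k-1}\,y' .
\]
These vectors have weight $k$. By \eqref{inv}, for $0<t<1$,
\begin{equation}\label{four}
\sum_k\la w_k,w'_k\ra t^k=(-1)^mt^{m+\ell}\la y',Y(x',1)Y(x,t)y\ra .
\end{equation}
Again by \eqref{inv}, the leading term of $Y(x',z)x$ is $(-1)^m\la x,x'\ra z^{-2m}\1$. So associativity in $V$ gives
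\begin{equation}\label{limit}
\lim_{t\to1^-}(1-t)^{2m}\sum_k\la w_k,w'_k\ra t^k=\la x,x'\ra\la y,y'\ra .
\end{equation}

\begin{lem}\label{Phi}
The map $\phi$ extends to an anti-linear automorphism $\Phi$ of $V$ with $\Phi(V^b)=V^{-b}$ for all $b\in B$.
\end{lem}

\begin{proof}
Let $\overline V$ be the complex conjugate VOA, with its anti-linear isomorphism $v\mapsto\bar v$. Identify $\overline U$ with $U$ by $\bar u=\phi(u)$. Then $\overline V=\bigoplus_b\overline{V^b}$ is another simple current extension of $U$. By the uniqueness of such extensions, it suffices to prove that $\overline{V^b}\cong V^{-b}$ as $U$-modules. In other words, we must show that the irreducible module $N=\overline{V^b}\boxtimes V^b$ is $U$. Put $\rho=\rho(N)$.

Choose $x,x'$ as above with $\la x,x'\ra=1$, and take $y=x'$ and $y'=x$. Then $w_k,w'_k\in U$, and $\phi(w_k)=\bar x_{2m-k-1}\bar y$, computed in $\overline V$. Using \eqref{inv} in $\overline V$, we obtain as in \eqref{four}
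\[
\sum_k\|w_k\|^2t^k=(-1)^mt^{2m}\la\bar y,Y_{\overline V}(\bar x,1)Y_V(x,t)y\ra .
\]
On the right is a product of two intertwining operators for $U$, of the forms $\overline{V^b}\times U\to\overline{V^b}$ and $V^b\times V^{-b}\to U$. By \cite{Hu1}, it converges for $0<t<1$. For $\frac12<t<1$ it equals a convergent iterate
\[
\la\bar y,\mathcal Y_2(\mathcal Y_1(\bar x,1-t)x,t)y\ra=(1-t)^{\rho-2m}t^{-\rho}\sum_{j\geq0}a_j\Big(\frac{1-t}{t}\Big)^j,
\]
where $\mathcal Y_1$ takes values in $N$ and the $a_j$ are constants. Hence
\[
\sum_k\|w_k\|^2t^k=O\big((1-t)^{\rho-2m}\big)\qquad\text{as }t\to1^-.
\]
The same bound holds for the $w'_k$. Indeed, $\overline{V^{-b}}\boxtimes V^{-b}$ is the contragredient of $N$, so it also has conformal weight $\rho$.

Since $|\la w_k,w'_k\ra|\leq\|w_k\|\,\|w'_k\|$, the Cauchy--Schwarz inequality gives
\[
\sum_k\la w_k,w'_k\ra t^k=O\big((1-t)^{\rho-2m}\big).
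\]
But the limit in \eqref{limit} equals $1$. Therefore $\rho\leq0$, and $N\cong U$ because $U$ is positive.
\end{proof}

Put $(u,v)=\la u,\Phi v\ra$. The weight spaces of the $V^b$ are mutually orthogonal for this sesquilinear form, and it is non-degenerate on each of them.

\begin{lem}\label{character}
There is a character $\varepsilon$ of $B$ such that $\varepsilon(b)^{-1}(\,,)$ is Hermitian and positive definite on $V^b$ for each $b$.
\end{lem}

\begin{proof}
By polarization, $V^b$ has a lowest weight vector $x$ with $(x,x)\neq0$. Take $x'=\Phi x$ and $y'=\Phi y$ in \eqref{limit}. Then $w'_k=\Phi w_k$, so
\begin{equation}\label{sign}
\lim_{t\to1^-}(1-t)^{2m}\sum_k(w_k,w_k)t^k=(x,x)(y,y)
\end{equation}
for every homogeneous $y$. If $y\in V^{-b}$, then $w_k\in U$ and the left side is non-negative. So the form $(x,x)(\,,)$ takes non-negative values on the diagonal of $V^{-b}$. It is therefore Hermitian and positive semidefinite there, and it is definite by non-degeneracy.

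Thus for each $a\in B$ there is a unique complex number $\varepsilon(a)$ of modulus $1$ such that $\varepsilon(a)^{-1}(\,,)$ is positive definite on $V^a$. Now take a homogeneous $y\neq0$ in $V^a$. The left side of \eqref{sign} lies in $\varepsilon(a+b)\R_{\geq0}$, and the right side lies in $\varepsilon(a)\varepsilon(b)\R_{>0}$. Hence $\varepsilon(a+b)=\varepsilon(a)\varepsilon(b)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ascent}]
Define $\Phi'=\varepsilon(b)^{-1}\Phi$ on $V^b$. By Lemma \ref{character}, $\Phi'$ is an anti-linear automorphism, and $\la u,\Phi'v\ra$ is a positive definite Hermitian form. Hermitian symmetry gives
\[
\la u,\Phi'v\ra=\overline{\la v,\Phi'u\ra}=\la\Phi'v,\Phi'^2u\ra
\]
for all $u,v$. Hence $\Phi'^2=1$, and $\Phi'$ is a unitary structure.
\end{proof}

\subsection{Unitary forms for holomorphic VOAs}

\begin{prop}\label{transfer}
If $V$ and $V'$ are connected holomorphic VOAs and $V'$ is unitary, then $V$ is unitary.
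\end{prop}

\begin{proof}
We may assume that they are neighbours, say $V^g\cong(V')^{g'}$. This VOA is unitary by Lemma \ref{descent}. By Proposition \ref{positive} it is positive and has group-like fusion. So Theorem \ref{ascent} applies to its extension $V$.
\end{proof}

Lattice VOAs are unitary, so Theorem \ref{chain}(1) and Proposition \ref{transfer} give our main result.

\begin{thm}\label{main}
Let $V$ be a strongly regular holomorphic VOA of central charge $c$. If $c-\rank V_1<24$, then $V$ is unitary.
\end{thm}

For example, a reductive Lie algebra of rank at most $8$ has dimension at most $248$. So every holomorphic VOA of central charge $32$ with $\dim V_1>248$ is unitary. Proposition \ref{solvable} extends the theorem as follows.

\begin{thm}\label{mainIsing}
A strongly regular holomorphic VOA $V$ of central charge $c$ is connected to a lattice VOA, and is unitary, in each of the following cases.
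\begin{enumerate}[{\rm(1)}]
\item $V$ has a conformal subVOA $V_K^G\otimes C$, where $G$ is finite solvable and $C$ is strongly regular of central charge less than $24$.
\item $V$ has a subVOA $V_K\otimes L(\frac12,0)^{\otimes2k}$ as in Proposition \ref{solvable}(2), and $c-\rank K-k<24$.
\end{enumerate}
\end{thm}

\begin{proof}
In both cases $V$ is connected to a holomorphic VOA of corank less than $24$. Apply Theorem \ref{chain}(1) and Proposition \ref{transfer}.
\end{proof}

\begin{rmk}
For $c=32$, eighteen mutually orthogonal Ising vectors suffice in (2), whereas a Virasoro frame has sixty-four. For $c=24$ two suffice. In that case Abe, Lam and Yamada \cite{ALY} have already shown that $V_1=0$ forces $V\cong V^\natural$.
\end{rmk}

The main theorem also applies beyond the holomorphic case.

\begin{cor}
Let $U$ be strongly regular and positive, with group-like fusion. If $d(U)<24$, then $U$ is unitary.
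\end{cor}

\begin{proof}
By \cite{Ni} there is a positive definite even lattice $K$ whose discriminant form is the negative of $D(U)$. The graph of an anti-isometry is an isotropic subgroup $H$ of $D(U\otimes V_K)$ with $H=H^\perp$. So Theorem \ref{EMS} gives a holomorphic simple current extension $V$ of $U\otimes V_K$. By Theorem \ref{pair} applied to $U$, we have $\rank V_1\geq\rank U_1+\rank K$, and hence $d(V)<24$. Thus $V$ is unitary. So are $U\otimes V_K$ and $U$, by Lemmas \ref{descent} and \ref{factor}.
\end{proof}

Finally we describe what happens at corank $24$.

\begin{thm}\label{boundary}
The following statements are equivalent.
\begin{enumerate}[{\rm(1)}]
\item Every holomorphic VOA of moonshine type is unitary.
\item Every holomorphic VOA $V$ with $d(V)\leq24$ is unitary.
\end{enumerate}
In particular, both follow from the conjecture of Frenkel, Lepowsky and Meurman \cite{FLM} that $V^\natural$ is the only VOA of moonshine type.
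\end{thm}

\begin{proof}
A VOA of moonshine type has corank $24$, so (2) implies (1). If (1) holds, then the VOAs $V_N\otimes W$ in Theorem \ref{chain}(2) are unitary, and (2) follows from Proposition \ref{transfer}. The last assertion holds because $V^\natural$ is unitary.
\end{proof}

\end{document}
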